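\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\wtU}{\widetilde{U}}
\newcommand{\wtX}{\widetilde{X}}
\newcommand{\wtu}{\widetilde{u}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\scrA}{\mathscr{A}}
\newcommand{\scrB}{\mathscr{B}}
\newcommand{\scrC}{\mathscr{C}}
\newcommand{\scrE}{\mathscr{E}}
\newcommand{\rmm}{\mathrm{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
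\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\disc}{disc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}

\begin{document}

\title[Rational points and disconnected stabilizers]{Asymptotics of rational points, nilpotent extensions and equidistribution for homogeneous spaces with disconnected stabilizers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Manin's conjecture over $\Q$, with Peyre's constant and equidistribution outside a thin set, for compactifications of homogeneous spaces whose fundamental group is an arbitrary nilpotent group of odd order. Let $G$ and $H^{\circ}$ be semisimple and simply connected, and let $H/H^{\circ}$ be constant, nilpotent and of odd order. If $H^{\circ}$ has finite centralizer, the conjecture holds for every smooth projective equivariant compactification of $G/H$. If $H$ is finite and meets the center trivially, and $G$ is almost simple and anisotropic, it holds for the compactifications dominating the quotient of the wonderful one. For isotropic $G$, such as $\SL_n$, we obtain the predicted order of magnitude on these compactifications. Both families contain varieties that are not stably rational over $\C$.
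\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The integral points of a homogeneous variety $G/H$ form finitely many orbits of an arithmetic group, and each orbit can be counted by an equidistribution theorem \cite{DRS,EMS}. Zhang \cite{Zha} used equivariant compactifications to decide when such a count agrees with the volume. He deduced a logarithmic version of Manin's conjecture for connected $H$ with small centralizer.

Manin's original conjecture \cite{FMT} is about rational points. For homogeneous spaces of semisimple groups it has been studied in \cite{STT,GMO,GO,GTT}, among other works. Very recently Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} treated compactifications of solvable groups, of semisimple groups, and of $G/H$ with $H$ connected reductive and $[H,H]$ spherical. In the works just cited the stabilizer is connected, up to a central subgroup.

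When $F:=H/H^{\circ}$ is nontrivial, a new difficulty appears. A rational point of $G/H$ determines a Galois extension of $\Q$ with group contained in $F$, and this extension is constant along $G(\Q)$-orbits. One therefore has to count number fields as well as the points in an orbit. This is a form of Malle's conjecture (compare \cite{Yas,LS}). It is a hard form, because the inertia types that contribute to the main term always generate $F$, as when fields are ordered by the product of the ramified primes. For nilpotent groups, Koymans and Pagano obtained asymptotics when these inertia types are central \cite{KP1}, and they studied the ordering by ramified primes for certain groups of class two \cite{KP2}.

In this paper we carry out the count of rational points when $F$ is nilpotent of odd order, with no restriction on its class.

\subsection{Manin conjecture for homogeneous spaces}

The following is in force throughout.

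\begin{assumption}\label{assumption}
$G$ is a simply connected semisimple group over $\Q$ and $H\subsetneq G$ is a $\Q$-subgroup such that
\begin{itemize}
\item $H^{\circ}$ is semisimple and simply connected (it may be trivial);
\item $F:=H/H^{\circ}$ is a constant nilpotent group of odd order.
\end{itemize}
$X$ is a smooth projective $G$-variety over $\Q$ containing $U:=G/H$ as a dense open orbit.
\end{assumption}

Since $U$ is affine, $D:=X\setminus U$ is a divisor. We do not ask it to have normal crossings. Let $D_{\alpha}$ be its $\Q$-irreducible components.

\subsubsection{Heights and measures}
The group $H$ has no nontrivial $\Q$-characters, so $U$ carries an invariant gauge form $\omega$. Write $-\operatorname{div}(\omega)=\sum\kappa_{\alpha}D_{\alpha}$. The measures induced by $\omega$ on $U(\Q_v)$ and $U(\A)$ are also denoted by $\omega$. Fix a smooth adelic metric on the anticanonical bundle of $X$ and put
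\[
\Ht_v(u):=\lVert\omega^{\vee}(u)\rVert_v^{-1},\qquad \Ht:=\prod_v\Ht_v:\;U(\A)\to\R_{>0}.
\]
Let $\nu_v:=\Ht_v^{-1}\omega$, a measure on $X(\Q_v)$. Peyre's Tamagawa measure $\nu$ on $X(\A)$ is the product of the $\nu_v$, regularized by the Artin $L$-function of $\Pic(X_{\Qbar})$.

\subsubsection{The prediction}
Let $\rho$ be the rank of $\Pic(X)$ and
\[
\alpha(X):=\frac{1}{(\rho-1)!}\int_{\mathrm{Eff}(X)^{\vee}}\exp\la K_X,y\ra\,dy,\qquad
\beta(X):=\#H^1(\Q,\Pic(X_{\Qbar})).
\]
The conjecture of Manin and Peyre \cite{FMT,Pey95,Pey03} predicts a thin set $Z\subset X(\Q)$ such that
\begin{equation}\label{eq:manin}
\#\{u\in X(\Q)\setminus Z,\ \Ht(u)\le B\}\sim\alpha(X)\beta(X)\,\nu\bigl(\overline{X(\Q)}\bigr)\,B(\log B)^{\rho-1}.
\end{equation}

\subsubsection{Theorems}
In Section \ref{sec:twists} we define a thin set $Z\supset D(\Q)$ that does not depend on the metric. Put $U(\Q)^*:=X(\Q)\setminus Z$. We consider two conditions. The first says that $H$ is large in the sense of \cite{Zha}, and the second concerns finite stabilizers.
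\begin{itemize}
\item[(C1)] The centralizer of $H^{\circ}$ in $G$ is finite.
\item[(C2)] $G$ is $\Q$-almost simple, $H$ is finite and meets the center of $G$ trivially, and $U\to G^{\mathrm{ad}}/H$ extends to a morphism $X\to W/H$. Here $W$ is the wonderful compactification of $G^{\mathrm{ad}}$.
\end{itemize}
The last requirement in (C2) can always be achieved by an equivariant blowup of $X$.

\begin{thm}\label{thm:main}
Assume either that \textup{(C1)} holds, or that \textup{(C2)} holds and $G$ is $\Q$-anisotropic. Then $\beta(X)=1$, and for every continuous function $f$ on $X(\A)$,
\[
\lim_{B\to\infty}\frac{1}{B(\log B)^{\rho-1}}\sum_{u\in U(\Q)^*,\ \Ht(u)\le B}f(u)=\alpha(X)\int f\,d\nu .
\]
In particular $X(\Q)$ is dense in $X(\A)$ and \eqref{eq:manin} holds.
\end{thm}

\begin{thm}\label{thm:order}
For every $X$ as in Assumption \ref{assumption},
\[
\#\{u\in U(\Q)^*,\ \Ht(u)\le B\}\ll B(\log B)^{\rho-1}.
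\]
Under \textup{(C2)} the matching lower bound holds for large $B$, whether or not $G$ is anisotropic.
\end{thm}

\subsection{A mean value theorem}
Both theorems rest on the next one, which needs nothing beyond Assumption \ref{assumption}. It says that on average over $[G]:=G(\A)/G(\Q)$, the number of rational points in a height ball is asymptotic to the adelic volume of the ball. This is an analogue, for rational points, of the Hardy--Littlewood property of \cite{BR}. Let $dg$ be the invariant probability measure on $[G]$ and
\[
c_0:=\Bigl((\rho-1)!\prod_{\alpha}\kappa_{\alpha}\Bigr)^{-1}.
\]

\begin{thm}\label{thm:mean}
For every continuous function $f$ on $X(\A)$,
\[
\mathcal M(B):=\int_{[G]}\ \sum_{u\in U(\Q)^*,\ \Ht(gu)\le B}f(gu)\,dg=\Bigl(c_0\int f\,d\nu+o(1)\Bigr)B(\log B)^{\rho-1}.
\]
\end{thm}

\subsection{Examples}
Let $F$ be any nilpotent group of odd order $n>1$.

\subsubsection{Example I}
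Let $G=\Sp_{2n}$ and $H=\SL_2^{\,n}\rtimes F$, where $F$ permutes $n$ orthogonal symplectic planes simply transitively. Condition (C1) holds, so \eqref{eq:manin} is true for every smooth projective equivariant compactification of $G/H$.

The group $H$ acts generically freely on $(\mathrm{Mat}_2)^n$, and the determinants identify the quotient birationally with $\mathbf A^n/F$. As $G$ is special and rational, $G/H$ is stably birational to $\mathbf A^n/F$. For Saltman's groups of order $\ell^9$ \cite{Sal}, with $\ell$ an odd prime, $X$ is therefore not stably rational over $\C$.

\subsubsection{Example II}
Embed $F$ by permutation matrices in the special unitary group $G$ of the form $\sum_{j=1}^n|z_j|^2$ over $\Q(i)$. Theorem \ref{thm:main} applies to every equivariant resolution of the normalization of $W/F$ in $G/F$. For $G=\SL_n$, Theorem \ref{thm:order} gives the order of magnitude $B(\log B)^{\rho-1}$ on the corresponding compactifications of $\SL_n/F$. For Saltman's groups these varieties are again not stably rational over $\C$.

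\subsection{Outline of the proof and future directions}

\subsubsection{Outline}
In Section \ref{sec:geometry} we unfold $\mathcal M(B)$ into a sum over homomorphisms $\varphi:\Gal_{\Q}\to F$. The weight of $\varphi$ is read off from the boundary. It depends on the images of inertia and of Frobenius at the primes where a point meets $D$.

Section \ref{sec:frobenius} is the main part. It shows that these Frobenius elements are jointly equidistributed, subject only to abelian reciprocity. By Koch's presentation \cite{Koch}, each of them is a word in the inertia elements. We choose the words at random among all those representing the given Frobenius element; random words serve as a heuristic model in \cite{BE}. Since $F$ is nilpotent, the value of a word is a polynomial function of the set of ramified primes. Varying a few primes in a cube and applying the Cauchy--Schwarz inequality leaves only the leading term. That term is controlled by Poitou--Tate duality and the Chebotarev theorem.

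The idea of varying primes in a cube is due to Smith \cite{Smi}. Our use of duality is close to the Poisson summation of \cite{AO}. The analytic input is a theorem of Lemke Oliver and Smith \cite{LOS}.

Theorem \ref{thm:mean} is deduced in Section \ref{sec:mean}. In Section \ref{sec:count} we remove the average over $[G]$. Under (C1) we use the theorem of Gorodnik and Oh \cite{GO} on adelic periods, and we exclude focusing by means of the boundary, in the spirit of \cite{HTT,Zha}. Under (C2) we use Hecke operators, as in \cite{GMO}.

\subsubsection{What remains to be done?}
Our proof uses that $F$ is constant and that $\Q$ has no nontrivial roots of unity of order dividing $|F|$. For groups of even order, and over general number fields, there are further reciprocity laws, and we do not treat them. For finite $H$ and isotropic $G$ we do not obtain the leading constant, because we do not control the escape of mass in $[G]$.

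\section*{Notations}
We view $\Qbar$ inside $\C$. Fix an odd multiple $e>1$ of the exponent of $F$, and put $\zeta:=\exp(2\pi i/e)$. The lower central series of a group $N$ is $\gamma_1N=N\supset\gamma_2N\supset\cdots$. Fix $c\ge1$ with $\gamma_{c+1}F=1$.

For a finite Galois module $M$ killed by $e$, let $M^*:=\Hom(M,\mu_e)$. Put $A:=F/\gamma_2F$. For a finite set $V$ of primes containing the divisors of $e$, we write $H^1_V(M)$ for the first cohomology of the Galois group of the maximal extension of $\Q$ unramified outside $V\cup\{\infty\}$.

\section{Arithmetic and Geometry of the Boundary}\label{sec:geometry}

\subsection{Picard group and effective cone}

\begin{lem}\label{lem:pic}
The $D_{\alpha}$ form a basis of $\Pic(X)$, the geometric components of $D$ form a basis of $\Pic(X_{\Qbar})\otimes\Q$, and $\kappa_{\alpha}\ge1$ for all $\alpha$. If $H$ lies in no proper parabolic $\Q$-subgroup of $G$, then $\alpha(X)=c_0$.
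\end{lem}

\begin{proof}
The units on $U_{\Qbar}$ are constant. As $G$ is simply connected, $\Pic(U_{\Qbar})$ is the character group $A^*$ of $H$, and $\Pic(U)=\Hom(F,\pm1)=0$. This gives the first two claims. The inequality $\kappa_{\alpha}\ge1$ holds for every reductive $H$: apply \cite[\S2.3]{Zha} to an equivariant log resolution of $(X,D)$.

For the last claim we show that the $D_{\alpha}$ generate the effective cone. If they do not, some nonzero regular function on $U$ vanishes along some $D_{\alpha}$. So does the finite-dimensional representation spanned by its translates. Evaluation at the base point is then a nonzero $H$-fixed rational vector of the dual representation, and its orbit closure contains $0$. By \cite{Kem}, the stabilizer of such a vector lies in a proper parabolic $\Q$-subgroup.
\end{proof}

The last hypothesis holds if $G$ is anisotropic. It also holds under (C1), because a semisimple subgroup of a proper parabolic subgroup lies in a Levi factor and so centralizes a nontrivial torus.

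\subsection{Twisted covers and the thin set}\label{sec:twists}
Let $\wtU:=G/H^{\circ}$, a right $F$-torsor over $U$, and let $\wtX$ be the normalization of $X$ in $\wtU$. Let $\Delta$ be a geometric component of the boundary of $\wtX$. Its inertia group in $F$ is cyclic, say of order $r$. Let $c_{\Delta}$ be the generator that acts on the normal direction by $\zeta^{e/r}$. Put $\kappa_{\Delta}:=\kappa_{\alpha}$ if $\Delta$ lies over $D_{\alpha}$.

The set of all $c_{\Delta}$ is stable under conjugation. The variety $X_{\Qbar}$ is unirational, hence simply connected. By purity of the branch locus,
\begin{equation}\label{eq:generate}
\text{the elements $c_{\Delta}$ generate $F$.}
\end{equation}

Under (C1) there are only finitely many connected groups between $H^{\circ}_{\Qbar}$ and $G_{\Qbar}$, and they are all semisimple (\cite[\S3]{EMV}, see also \cite[\S6.1]{Zha}). Fix a finite Galois extension $E/\Q$ that contains $\mu_e$ and splits $G$, and over which every $\Delta$ is defined. Under (C1) we also require the intermediate groups to be defined over $E$.

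Let $\Hom^*$ be the set of $\varphi\in\Hom(\Gal_{\Q},F)$ such that $F$ is generated by the images of the inertia groups at the primes unramified in $E$. Such a $\varphi$ satisfies $\varphi(\Gal_E)=F$.

For a field $k\supset\Q$ and $\varphi\in\Hom(\Gal_k,F)$, let $\pi:U_{\varphi}\to U_k$ be the twist of $\wtU$ with
\[
U_{\varphi}(k)=\{\wtu\in\wtU(\overline k)\mid\gamma\wtu=\wtu\,\varphi(\gamma)\text{ for all }\gamma\in\Gal_k\}.
\]
Every $u\in U(k)$ comes from exactly $|F|$ pairs $(\varphi,\wtu)$, and the $\varphi$ that occur are conjugate.

Let $U(\Q)^*$ be the set of $u\in U(\Q)$ whose $\varphi$ lies in $\Hom^*$, and let $Z:=X(\Q)\setminus U(\Q)^*$. If $\varphi\notin\Hom^*$, then its composition with some surjection $F\to\Z/\ell$ is ramified only at primes ramified in $E$. There are finitely many such characters. So the points of $Z\cap U(\Q)$ lift to finitely many geometrically integral covers of prime degree, and $Z$ is thin.

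The variety $U_{\varphi}$ is homogeneous under $G$, with simply connected semisimple geometric stabilizers. Such a space has points over every $p$-adic field and satisfies the Hasse principle \cite[\S7]{Bor}. It has real points because $\varphi$ kills complex conjugation. By the theorems of Kneser, Harder and Chernousov \cite[Ch.~6]{PR}, every $G(\A)$-orbit in $U_{\varphi}(\A)$ contains exactly one $G(\Q)$-orbit of rational points.

Given $\wtu\in U_{\varphi}(\A)$, write $\wtu=g\wtu_0$ with $\wtu_0$ rational, and let $H_0$ be the stabilizer of $\wtu_0$. Let $\rmm_{\wtu}$ be the translate by $g$ of the invariant probability measure on $H_0(\A)/H_0(\Q)\subset[G]$. It depends only on $\wtu$. Define a measure on $\bigsqcup_{\varphi\in\Hom^*}U_{\varphi}(\A)$ by
\[
\mu_B:=|F|^{-1}\,\pi^*\omega\big|_{\{\Ht\le B\}} .
\]
Here and below, functions on $U(\A)$ are pulled back by $\pi$ without change of notation. The Tamagawa numbers of $G$ and $H_0$ are $1$. Hence unfolding gives, for bounded continuous $\psi$ on $[G]$,
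\begin{equation}\label{eq:unfold}
\int_{[G]}\psi(g)\sum_{u\in U(\Q)^*,\ \Ht(gu)\le B}f(gu)\,dg=\int f(\wtu)\,\rmm_{\wtu}(\psi)\,d\mu_B(\wtu).
\end{equation}
In particular $\mathcal M(B)=\int f\,d\mu_B$.

\subsection{Local volumes}
A \emph{marking} of a prime $p$ is a decomposition group at $p$ in $\Gal_{\Q}$, together with a Frobenius lift $\sigma_p$ and an inertia element $\tau_p$ in it. If $p\nmid e$, we require $\tau_p(p^{1/e})=\zeta p^{1/e}$. If $p\mid e$, we require $\tau_p$ to generate both the tame inertia and the Galois group of the cyclotomic $\Z_p$-extension.

For odd $p$, the maximal pro-$p$ quotient of $\Gal_{\Q_p}$ is free of rank two. So $\varphi\mapsto(\varphi(\tau_p),\varphi(\sigma_p))$ identifies $\Hom(\Gal_{\Q_p},F)$ with
\[
R_p:=\{z=(x,y)\in F^2\mid yxy^{-1}x^{-p}\text{ has order a power of }p\}.
\]
The homomorphism $(x,y)$ is unramified if and only if $x=1$.

Let $S$ be a finite set of primes containing those ramified in $E$. We take it so large that all the geometric data, including the metric and a log resolution of $(X,D)$, have good reduction outside $S$. For $p\notin S$, $z=(x,y)\in R_p$, $s\in\Gal(E/\Q)$ and $k\ge0$, put
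\begin{align*}
a_p(z,k)&:=\pi^*\omega\bigl(\{\wtu\in U_z(\Q_p)\mid\Ht_p(\wtu)=p^k\}\bigr),\\
\mathsf d(s,z,k)&:=\#\{\Delta\mid c_{\Delta}=x,\ s\Delta=\Delta y,\ \kappa_{\Delta}=k\}.
\end{align*}

\begin{lem}\label{lem:local}
We have $a_p(z,0)=1+O(p^{-2})$ if $x=1$, and $a_p(z,0)=0$ otherwise. For all small $\delta>0$, uniformly in $p\notin S$ and in the marking,
\[
\sum_{k\ge1}\bigl|a_p(z,k)-p^{k-1}\mathsf d(\sigma_p,z,k)\bigr|\,p^{-k(1-\delta)}\ll p^{-1-\delta}.
\]
\end{lem}

\begin{proof}
Since $\kappa_{\alpha}\ge1$, the points of height $1$ are those of $U(\Z_p)$, and the torsor is unramified at them. A semisimple group of dimension $m$ over $\mathbb F_p$ has $p^m(1+O(p^{-2}))$ points. With Lang's theorem this gives the first claim.

Let $n:=\dim X$. Call $u\in U(\Q_p)$ transversal if it meets the smooth locus of $D$ with multiplicity one. The points that are neither integral nor transversal have $\nu_p$-measure $O(p^{-2})$. On a log resolution one sees that $\int\Ht_v^{4\delta}d\nu_v$ is bounded uniformly in $v$ for small $\delta$ (see \cite{CLT}). By H\"older's inequality, these points contribute $O(p^{-3/2})$ to the sum.

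It remains to treat transversal points. Let $\overline u$ be a smooth $\mathbb F_p$-point of $D$, with local equation $t$, and let $o\in\Delta(\overline{\mathbb F}_p)$ lie over it. By Abhyankar's lemma, $\wtX$ is given \'etale locally at $o$ by $\varpi^r=t$. So the points $\wtu$ that reduce to $o$ and lie over a transversal $u$ correspond to the roots $\varpi=p^{1/r}\epsilon$ of $t(u)$, where $\epsilon$ is an unramified unit. Each of them satisfies $\tau_p\wtu=\wtu c_{\Delta}$.

The equation $\sigma_p\wtu=\wtu y$ forces $\sigma_po=oy$. Given that, it prescribes $\sigma_p(\epsilon)/\epsilon\in\mu_r$, that is, it prescribes $\overline\epsilon^{\,p-1}$. This leaves $p-1$ values of $\overline\epsilon$, and each has $\overline\epsilon^{\,r}\in\mathbb F_p^{\times}$. Each value accounts for a set of $u$ of $\nu_p$-measure $p^{-n-1}$.

By the Lang--Weil estimate, the number of such $o\in\Delta$ with $\sigma_po=oy$ is $p^{n-1}(1+O(p^{-1/2}))$ if $\sigma_p\Delta=\Delta y$, and it is zero otherwise. Finally $\omega=p^{\kappa_{\Delta}}\nu_p$ at these points.
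\end{proof}

The proof also shows that $(c_{\Delta},y)\in R_p$ whenever $\sigma_p\Delta=\Delta y$. Hence $|F|^{-1}\sum_{z,k}\mathsf d(\sigma_p,z,k)$ is the number of geometric components of $D$ fixed by $\sigma_p$. Its mean over $\Gal(E/\Q)$ is $\rho$.

\subsection{Brauer classes and adelic volumes}
We write the local Tate pairing multiplicatively, as $\la\xi,h\ra_p=\exp(\pm2\pi i\operatorname{inv}_p(\xi\cup h))$ for $\xi\in H^1(\Q_p,M)$ and $h\in H^1(\Q_p,M^*)$. With a suitable sign, independent of $p$, the formula for the residue of a cup product reads
\begin{equation}\label{eq:tame}
\la\xi,h\ra_p=h(\sigma_p)\bigl(\xi(\tau_p)\bigr)\qquad\text{if $p\nmid e$ and $M$, $h$ are unramified at $p$.}
\end{equation}

A class $h\in H^1(\Q,A^*)$ defines $h\cup[\wtU/\gamma_2F]\in\Br(U)$. Its value at a point of $\pi(U_z(\Q_p))$ is $\la z,h\ra_p$. For $u\in U(\A)$ let $\la u,h\ra$ be the product of these values.

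\begin{lem}\label{lem:brauer}
If $h\ne0$, this class does not extend to $X$. Consequently $\beta(X)=1$.
\end{lem}

\begin{proof}
If the class extends, it vanishes on $X(\Q_p)$ for almost all $p$. For $p\equiv1\bmod e$, every pair $(x,1)$ lies in $R_p$ and comes from a point of $U(\Q_p)$. By \eqref{eq:tame}, $h(\sigma_p)$ is trivial for almost all such $p$. So $h$ comes from $H^1(\Gal(\Q(\mu_e)/\Q),A^*)$. This group vanishes, since complex conjugation is central and acts by $-1$, and $e$ is odd.

Modulo constants, these cup products exhaust the algebraic Brauer group of $U$ \cite[Theorem 4.1.1]{Sko}. Hence $H^1(\Q,\Pic(X_{\Qbar}))=\Br_1(X)/\Br(\Q)=0$.
\end{proof}

Let $\scrB:=H^1(\Gal(E/\Q),A^*)$, a finite group.

\begin{prop}\label{prop:volume}
Let $f>0$ be continuous and depend only on the places in $S\cup\{\infty\}$. Then
\[
\mathcal V(B):=\int_{\Ht\le B}f(u)\sum_{h\in\scrB}\la u,h\ra\,d\omega(u)\sim c_0\int f\,d\nu\cdot B(\log B)^{\rho-1}.
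\]
\end{prop}

\begin{proof}
For each $\alpha$ choose $\Delta$ over $D_{\alpha}$, and let $k_{\alpha}\subset E$ be the field of definition of its image in $X$. For $h\in\scrB$, the formula $\theta_{\alpha,h}(\gamma):=h(\gamma)(c_{\Delta})$ defines a character of $\Gal(E/k_{\alpha})$. Up to sign, it is the residue along $D_{\alpha}$ of the Brauer class of $h$. By purity and Lemma \ref{lem:brauer}, some $\theta_{\alpha,h}$ is nontrivial when $h\neq0$.

By \eqref{eq:tame}, $|F|^{-1}\sum_z\mathsf d(\sigma_p,z,k)\la z,h\ra_p$ is the trace of $\sigma_p$ on $\bigoplus_{\kappa_{\alpha}=k}\operatorname{Ind}\theta_{\alpha,h}$. Lemma \ref{lem:local} therefore gives
\[
\int_{U(\A)}f(u)\la u,h\ra\Ht(u)^{-s}d\omega(u)=\Phi_h(s)\prod_{\alpha}L\bigl(1+\kappa_{\alpha}(s-1),\theta_{\alpha,h}\bigr),
\]
with $\Phi_h$ holomorphic in a neighborhood of $\Re s\ge1$. The only possible pole on $\Re s=1$ is at $s=1$. For $h\neq0$ its order is less than $\rho$. For $h=0$ its order is $\rho$, and the leading coefficient is $\prod\kappa_{\alpha}^{-1}\int f\,d\nu$, by Lemma \ref{lem:pic} and the definition of $\nu$. Since $\sum_h\la u,h\ra\ge0$, Delange's Tauberian theorem applies.
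\end{proof}

\section{Equidistribution of Frobenius Elements at Ramified Primes}\label{sec:frobenius}

Only $F$, $E$ and $S$ enter this section. Let $B$ be large and
\[
L:=\log\log B,\qquad B_1:=\exp(L^{10}),\qquad B_2:=\exp(L^{50}).
\]
A quantity is \emph{negligible} if it is $O(\exp(-\eta L^4))$ for some fixed $\eta>0$. This property survives taking a fixed root and multiplying by $\exp(O(L^2))$. The word \emph{bounded} means at most $m_0$, a constant chosen large enough in terms of $F$ and $E$.

\subsection{Cells, words and boxes}

\subsubsection{Random markings}
Fix a representative of each conjugacy class of $\Gal(E/\Q)$. Fix a marking of every prime, such that $\sigma_p|_E$ is one of these representatives for $p\notin S$.

The conjugate of a marking by $g\in\Gal_{\Q}$ is $(g\tau_p^ag^{-1},g\sigma_pg^{-1})$, where $1\le a\le e$ restores the normalization. For $g\in\Gal_E$ we have $a=1$. We conjugate the markings by independent Haar random elements $g_p$. For $p\le B_1$ we take $g_p$ in $\Gal_E$. For $p>B_1$ we take it in the preimage of the centralizer of $\sigma_p|_E$.

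\subsubsection{Cells}
We quote \cite[Definition 1.8, Theorem 1.9]{LOS}. Fix $0<\ep<1$. Among the nontrivial Galois extensions $K/\Q$ of bounded degree there is a set of \emph{bad} ones, of which at most $t^{\ep+o(1)}$ have discriminant at most $t$. If $K$ is not bad, every faithful irreducible character $\chi$ of $\Gal(K/\Q)$ satisfies
\begin{equation}\label{eq:LOS}
\Bigl|\sum_{p\le t}\chi(p)\Bigr|\le t\exp(-c'\sqrt{\log t})\qquad\text{for }t\ge(\log\disc K)^{2+m_0/(2\ep)},
\end{equation}
where $c'=c'(\ep,m_0)>0$.

Take $\ep:=1/(5m_0^2)$. Let $\scrE$ be the set of primes $q$ that ramify in a bad field of discriminant at most $q^{2m_0^2}$. Then $\#(\scrE\cap[1,t])\ll t^{1/2}$.

A \emph{cell} of type $s$ is a set
\[
P=\{p\notin\scrE\mid t<p\le(1+L^{-3})t,\ \sigma_p|_E=s\},
\]
where $s$ is one of the representatives and $t=B_1(1+L^{-3})^j\le B^2/2$ with $j\in\Z_{\ge0}$. It has $\asymp tL^{-3}/\log t$ elements. The cell is \emph{high} if $t\ge B_2$. A set of primes is \emph{admissible} if it consists of at most $2L^2$ primes not exceeding $B_1$ and a bounded number of primes lying in cells.

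\begin{lem}\label{lem:cheb}
Let $K/\Q$ be Galois of bounded degree, containing $E$ with $[K:E]$ odd. Assume that $K$ is unramified outside the union of $S$ and an admissible set. Let $p$ be uniformly random in a high cell of type $s$. Then, up to a negligible error, $\sigma_p|_K$ is uniformly distributed among the elements over $s$.
\end{lem}

\begin{proof}
Because the marking is random, it suffices to treat conjugacy classes. So we show that $t^{-1}\sum_{p\le t}\chi(p)$ is negligible for $t\ge B_2$ and every nontrivial irreducible $\chi$. Let $K'$ be the field cut out by $\chi$, and let $q$ be its largest ramified prime. Then $\disc K'\ll\exp(2m_0L^{12})\,q^{m_0^2}$.

If $\log q>L^{13}$, then $q$ lies in a cell and $\disc K'\le q^{2m_0^2}$. So $K'$ is not bad, and \eqref{eq:LOS} applies because $\log\disc K'\ll\log B$.

Otherwise $\log\disc K'\ll L^{13}$, and the effective Chebotarev theorem \cite{LO} applies. An exceptional zero would come from a quadratic subfield \cite{Sta}. Such a subfield lies in the fixed field $E$, so the zero is bounded away from $1$.
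\end{proof}

\subsubsection{Words}
For a finite set $\Sigma$ of primes, let $\calF_{\Sigma}$ be the product, over the primes $\ell\mid e$, of the free pro-$\ell$ groups on letters $t_p$, $p\in\Sigma$. Let $\calG_{\Sigma}$ be the product of the Galois groups of the maximal pro-$\ell$ extensions of $\Q$ unramified outside $\Sigma$. We omit $\Sigma$ when it is the set of all primes up to $B^2$.

By the Kronecker--Weber theorem, $t_p\mapsto\tau_p$ defines a surjection $\calF\to\calG$. Killing the generators outside $\Sigma$ turns it into $\calF_{\Sigma}\to\calG_{\Sigma}$. Hence the kernel of the first map surjects onto the kernel of the second.

Given the markings, choose independently for each $p$ a Haar random \emph{word} $w_p\in\calF$ in the preimage of $\sigma_p$. A \emph{coloring} is a family $x=(x_p)$ of elements of $F$, with $x_p=1$ for $p>B^2$. Let $w(x)\in F$ be the value of $w\in\calF$ under $t_p\mapsto x_p$. The next lemma is Koch's presentation \cite[Ch.~11]{Koch}.

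\begin{lem}\label{lem:koch}
There is at most one $\varphi:\Gal_{\Q}\to F$ with $\varphi(\tau_p)=x_p$ for all $p$. It exists if and only if $(x_p,w_p(x))\in R_p$ whenever $x_p\ne1$. In that case $\varphi(\sigma_p)=w_p(x)$.
\end{lem}

\begin{proof}
Only the sufficiency needs proof. By induction, $\varphi$ exists modulo a central subgroup $\Z/\ell$. The pairs $(x_p,w_p(x))$ are local lifts. Since $H^2(\Q,\Z/\ell)$ injects into the product of its localizations, there is a global lift. Twist it by a Dirichlet character so that it agrees with the local lifts on all inertia groups.
\end{proof}

\begin{lem}\label{lem:word}
Let $\Sigma$ be admissible, fix the markings at $\Sigma$, and let $Q$ be a quotient of $\calF_{\Sigma}$ of bounded order. Let $p$ be random in a high cell. Up to a negligible error, the image of $w_p$ in $Q$ is uniform on a coset of a normal subgroup. This subgroup contains $t_q$ for every $q\in\Sigma$ unramified in $E$.
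\end{lem}

\begin{proof}
Let $\Gamma$ be the quotient of $Q$ by the image of $\ker(\calF_{\Sigma}\to\calG_{\Sigma})$. By Lemma \ref{lem:cheb}, $\sigma_p$ is equidistributed in a coset of the image of $\Gal_E$ in $\Gamma$. This image is normal and contains the $\tau_q$ in question. The word $w_p$ is uniform in the fiber of $Q\to\Gamma$ over $\sigma_p$.
\end{proof}

\subsubsection{Boxes}
A \emph{box} consists of
\begin{itemize}
\item a set $V\supset S$ of primes not exceeding $B_1$;
\item cells $P_1,\dots,P_n$, not necessarily distinct, with $|V|+n\le2L^2$;
\item colors $x_i\in F$ for $i\in I:=V\sqcup\{1,\dots,n\}$.
\end{itemize}
An index $i$ is \emph{high} if $P_i$ is high. The box is \emph{rich} if $F$ is generated by the colors that occur at more than $c$ high indices.

Put $p_v:=v$ for $v\in V$, and choose $p_i\in P_i$ uniformly and independently. Color $p_i$ by $x_i$ and every other prime by $1$. Call this coloring $x$, and put
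\[
Y:=\bigl(w_{p_i}(x)\bigr)_{i\in I}\in F^I .
\]
Probabilities refer to the choice of the primes, the markings and the words. Two of the sampled primes coincide with negligible probability. We ignore this event here, and also when some primes are sampled twice below.

\subsection{Main statements}

\begin{prop}\label{prop:upper}
Assume that the colors at the primes unramified in $E$ generate $F$. Let $n'$ be the number of high indices. Then $\PP(Y=y)\ll|F|^{-n'}$ for every $y\in F^I$.
\end{prop}

\begin{prop}\label{prop:equi}
Assume that the box is rich. Let $y\in F^I$ satisfy $z_i:=(x_i,y_i)\in R_{p_i}$ for all $i$. Then, up to a negligible error,
\[
\PP(Y=y)=|F|^{-|I|}\sum_{h\in\scrB}\ \prod_{i\in I}\la z_i,h\ra_{p_i}.
\]
\end{prop}

The set $R_{p_i}$ depends only on the cell of $p_i$. By \eqref{eq:tame}, so does $\la z_i,h\ra_{p_i}$.

\subsection{Derivatives of words}
Let $N$ be a normal subgroup of $F$, let $x$ be a coloring, and let $q_1,\dots,q_d$ be distinct primes with colors in $N$. For $J\subset\{1,\dots,d\}$, let $x_J$ be obtained from $x$ by \emph{erasing} the colors of the $q_j$ with $j\notin J$, that is, by replacing them with $1$. Let $x^{\flat}$ be obtained from $x$ by erasing every color in $N$ except those of the $q_j$.

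\begin{lem}\label{lem:cube}
There is a group word $\Theta$, depending only on $d$, such that for all $w\in\calF$
\[
T(w):=w(x^{\flat})\,\Theta\bigl((w(x^{\flat}_J))_J\bigr)^{-1}\in\gamma_dN,\qquad
w(x)\equiv T(w)\,\Theta\bigl((w(x_J))_J\bigr)\mod\gamma_{d+1}N,
\]
where $J$ runs over the proper subsets of $\{1,\dots,d\}$. Moreover:
\begin{itemize}
\item[(1)] if $u\in\calF$ has $u(x^{\flat}_J)=1$ for all proper $J$, then $T(uw)=u(x^{\flat})T(w)$;
\item[(2)] $T(w)=T(w\overline w^{-1})$, where $\overline w$ is $w$ with the letter $t_{q_d}$ deleted;
\item[(3)] modulo $\gamma_{d+1}N$, the map $T$ is a homomorphism on the normal closure of $t_{q_d}$.
\end{itemize}
\end{lem}

\begin{proof}
We use the cube groups of Host and Kra \cite{HK}. Put $\gamma_0N:=F$. An upper face of a cube $\{0,1\}^m$ is defined by setting some coordinates equal to $1$. Let $C_k$ be the group of $F$-valued functions on the cube generated by those that equal an element of $\gamma_{k+r}N$ on an upper face of codimension $r$, and $1$ elsewhere. Taking commutators of generators shows that $C_{k+1}$ is normal in $C_k$.

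The restrictions to $\ep_j=1$ and to $\ep_j=0$ are homomorphisms from $C_k$ to the group $C_k$ of the smaller cube. On generators they agree modulo $C_{k+1}$. So the derivative $\partial_j\phi:=\phi|_{\ep_j=1}\cdot(\phi|_{\ep_j=0})^{-1}$ maps $C_k$ into $C_{k+1}$.

Take $m=d+1$. For $j\le d$ let $\ep_j$ switch the color of $q_j$ on or off, and let $\ep_{d+1}$ switch all the other colors in $N$. The values of $w$ form a function $\phi\in C_0$. The function $\partial_1\cdots\partial_d\phi$ of $\ep_{d+1}$ takes values in $\gamma_dN$ and is constant modulo $\gamma_{d+1}N$. Its two values have the form $w(x)\Theta^{-1}$ and $w(x^{\flat})\Theta^{-1}$. This proves the displayed claims, and (1) is then clear. Part (2) holds because $\partial_d$ is applied first.

For (3), let $k,k'$ lie in the normal closure of $t_{q_d}$. Consider the values of $kk'$ on $x^{\flat}$, with switches for $q_1,\dots,q_{d-1}$ and two separate switches for the color of $q_d$ in $k$ and in $k'$. After applying $\partial_1\cdots\partial_{d-1}$, the four remaining values are $T(kk')$, $T(k)$, $T(k')$ and $1$. Two further derivatives give an element of $\gamma_{d+1}N$.
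\end{proof}

\subsubsection{Reduction to the leading term}\label{sec:CS}
Both propositions are proved one layer at a time. Let $\scrA'\subset\scrA$ be normal subgroups of $F^I$ with abelian quotient. By Fourier inversion,
\[
\PP(Y\in\scrA'y)=[\scrA:\scrA']^{-1}\,\PP(Y\in\scrA y)
\]
up to a negligible error, provided that
\[
\Phi_{\psi}:=\one_{Y\in\scrA y}\cdot\psi(Yy^{-1})
\]
has negligible mean for every nontrivial character $\psi=(\psi_i)$ of $\scrA/\scrA'$.

To bound this mean we select a bounded number $r$ of the random primes and call them \emph{variables}. A quantity is \emph{lower} if it does not depend on at least one of the variables. Suppose that $\Phi_{\psi}=\Psi\cdot\Phi'$, where $|\Psi|=1$ and $\Phi'$ is a function of $O(L^2)$ lower quantities with values in $F$.

Split according to the values of these quantities. This writes $\Phi'$ as a sum of $\exp(O(L^2))$ products of lower functions of modulus at most $1$. Apply the Cauchy--Schwarz inequality once for each variable, with all other randomness frozen, and then apply H\"older's inequality. We get
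\begin{equation}\label{eq:CS}
|\EE\,\Phi_{\psi}|\le\exp(O(L^2))\,(\EE\,\square\Psi)^{1/2^r},\qquad
\square\Psi:=\prod_{\ep\in\{0,1\}^r}\Psi(q_1^{\ep_1},\dots,q_r^{\ep_r})^{(-1)^{|\ep|}},
\end{equation}
where $q_j^0,q_j^1$ are independent samples of the $j$-th variable. So it suffices to show that $\EE\,\square\Psi$ is negligible.

\subsection{Proof of Proposition \ref{prop:upper}}
Call a color frequent if it occurs at least $c$ times among the indices $1,\dots,n$. Reserve $c$ indices for each frequent color. Let $N$ be the normal closure of the frequent colors. Let $I'$ be the set of unreserved high indices with color in $N$, so that $|I'|\ge n'-O(1)$.

Condition on the set $\Sigma_0$ of those $p_i$ whose color is outside $N$. It is admissible. Its primes that are unramified in $E$ have colors generating $F/N$. We prove by induction on $d$ that $(Y_i)_{i\in I'}$ is uniformly distributed modulo $\gamma_dN$, up to a negligible error. The case $d=c+1$ gives the proposition.

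For $d=1$, the class of $Y_i$ is the image of $w_{p_i}$ under $\calF_{\Sigma_0}\to F/N$. Given the markings at $\Sigma_0$, these images are independent. They are uniform by Lemma \ref{lem:word}.

To pass from $d$ to $d+1$, let $\psi_{i_0}$ be nontrivial on $\gamma_dN/\gamma_{d+1}N$, with $i_0\in I'$. This group is generated by the $d$-fold commutators of elements $g_ja_jg_j^{-1}$, with $a_j$ frequent and $g_j\in F$. Such a commutator depends only on the classes of the $g_j$ modulo $N$. So we may take $g_j=u_j(x)$ with $u_j\in\calF_{\Sigma_0}$. Choose a commutator on which $\psi_{i_0}$ is nontrivial. As variables take distinct reserved primes $q_1,\dots,q_d$ with colors $a_1,\dots,a_d$, together with $p:=p_{i_0}$.

Apply Lemma \ref{lem:cube} to $q_1,\dots,q_d$. All the $w_{p_i}(x_J)$ with $i\in I'$ and $J$ proper are lower. For $i\ne i_0$ the term $T(w_{p_i})$ is lower too, since $x^{\flat}$ does not involve $p$. So \eqref{eq:CS} holds with $\Psi:=\psi_{i_0}(T(w_p))$.

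Condition on $\Sigma:=\Sigma_0\cup\{q_j^0,q_j^1\}_j$ and its markings. Then $\square\Psi=\Xi(w_p)\overline{\Xi(w_{p'})}$, where $p,p'$ are the two samples of the last variable and $\Xi$ is a function on a quotient of $\calF_{\Sigma}$ of bounded order. Let $u$ be the $d$-fold commutator of the words $u_jt_{q_j^0}u_j^{-1}$. Its value is $1$ unless all the $q_j^0$ are colored. By Lemma \ref{lem:cube}(1), $\Xi(uw)/\Xi(w)$ is a constant different from $1$. By Lemma \ref{lem:word}, the mean of $\Xi(w_p)$ is negligible. \qed

\subsection{Proof of Proposition \ref{prop:equi}}
For $d\ge2$ put
\[
\scrA_d:=(\gamma_dF)^V\times(\gamma_{d-1}F)^n .
\]
The shift in the second factor reflects that $w_{p_i}$ itself varies with $p_i$. We compute $\PP(Y\in\scrA_2y)$ in Step 1. In Steps 2--5 we pass from $\scrA_d$ to $\scrA_{d+1}$ as in Section \ref{sec:CS}. Since $\scrA_{c+2}=1$, this proves the proposition.

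\subsubsection{Step 1, the abelian layer}
By Lemma \ref{lem:koch}, the coloring defines $\varphi:\Gal_{\Q}\to A$. The event $Y\in\scrA_2y$ says that $\varphi_v$ equals the image of $z_v$ for all $v\in V$. The two differ by an unramified character.

Kummer theory over $\Z[1/V]$ shows that the pairing between $\prod_{v\in V}H^1_{\mathrm{ur}}(\Q_v,A)=A^V$ and $H^1_V(A^*)$ is perfect. By reciprocity and \eqref{eq:tame}, the indicator of the event is
\[
|A|^{-|V|}\sum_{h\in H^1_V(A^*)}\ \prod_{v\in V}\la z_v,h\ra_v\prod_{i=1}^n h(\sigma_{p_i})(x_i).
\]
If $h\notin\scrB$, then $h$ restricts to a nonzero homomorphism $\Gal_E\to A^*$. As the box is rich, $\gamma\mapsto h(\gamma)(x_i)$ is nontrivial on $\Gal_E$ for some high $i$. By Lemma \ref{lem:cheb}, the term of $h$ has negligible mean. Hence, up to a negligible error,
\[
\PP(Y\in\scrA_2y)=|A|^{-|V|}\sum_{h\in\scrB}\prod_{i\in I}\la z_i,h\ra_{p_i}.
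\]

\subsubsection{Step 2, the leading term}
Let $\psi$ be a nontrivial character of $\scrA_d/\scrA_{d+1}$. Since the box is rich, we can choose $d$ variables $q_1,\dots,q_d$ in one of the following ways.
\begin{itemize}
\item[(i)] For some $v\in V$, $\psi_v$ is nontrivial on the iterated commutator of the colors of $q_1,\dots,q_d$.
\item[(ii)] For some $1\le i\le n$, we have $q_1=p_i$, and $\psi_i$ is nontrivial on the iterated commutator of the colors of $q_2,\dots,q_d$.
\end{itemize}
In both cases we take $q_d$ high.

Apply Lemma \ref{lem:cube} with $N=F$. Let $T$ be the leading term for all the variables, and $T_j$ the one for the variables other than $q_j$. Then:
\begin{itemize}
\item for $v\in V$, $Y_v$ modulo $\gamma_{d+1}F$ is $T(w_v)$ times a word in lower quantities;
\item at a variable $q_j$, the coordinate of $Y$ modulo $\gamma_dF$ is $T_j(w_{q_j})$ times a word in lower quantities;
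\item at every other index, $Y_i$ modulo $\gamma_dF$ is a word in lower quantities.
\end{itemize}
So \eqref{eq:CS} holds with
\[
\Psi:=\prod_{v\in V}\psi_v(T(w_v))\prod_{j=1}^d\psi_{q_j}(T_j(w_{q_j})),
\]
where $\psi_{q_j}$ is the component of $\psi$ at the index of $q_j$.

Write $p,p'$ for the two samples of $q_d$. Condition on $\Sigma:=\{q_j^0,q_j^1\mid j<d\}$, and put $V':=V\cup\Sigma$ and $\Sigma':=\Sigma\cup\{p,p'\}$. The product $\square\Psi$ depends only on the images of the words in $\calF_{\Sigma'}$, so we regard them as lying there. Let $w\mapsto\overline w$ be the retraction onto $\calF_{\Sigma}$, with kernel $\calK$. By Lemma \ref{lem:cube}(2) and (3),
\[
\square\Psi=\Xi(w_p)\overline{\Xi(w_{p'})}\prod_{v\in V'}\lambda_v(w_v\overline w_v^{-1}),
\]
where $\Xi$ is a function on $\calF_{\Sigma}$ and the $\lambda_v$ are characters of $\calK$.

Let $M$ be the quotient of $\calK$ by the intersection of all conjugates of the groups $\ker\lambda_v$. The functions $\Xi$ and $\lambda_v$ all factor through the evaluations at $O(1)$ fixed colorings. So $M$ is a module of bounded order killed by $e$. The action on $M$ and the function $\Xi$ factor through a quotient $Q$ of $\calF_{\Sigma}$ of bounded order. These data do not depend on the values of $p$ and $p'$. They satisfy:
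\begin{itemize}
\item[(a)] the image $b$ of $t_p$ generates the module $M$, and $t_{p'}$ maps to $-b$;
\item[(b)] no nonzero submodule of $M$ is killed by all the $\lambda_v$;
\item[(c)] either $Q$ acts nontrivially on $M$, or $\lambda_v\ne1$ for some $v\in\Sigma$.
\end{itemize}
Part (a) holds because $p$ and $p'$ enter $\square\Psi$ with opposite signs, and (b) holds by definition.

For (c) in case (i), let $u$ be the iterated commutator of $t_{q_1^0},\dots,t_{q_{d-1}^0},t_p$. By Lemma \ref{lem:cube}(1), $\lambda_v(u)\ne1$. As $d\ge2$, the image of $u$ in $M$ would vanish if the action were trivial. In case (ii), omit $t_{q_1^0}$ from $u$. Then $\lambda_{q_1^0}(u)\neq1$.

\subsubsection{Step 3, averaging over the words and markings}
The map $\mathsf D(w):=w\overline w^{-1}\in M$ is a cocycle on $\calF_{\Sigma'}$. Let $R:=\ker(\calF_{\Sigma'}\to\calG_{\Sigma'})$. Given the markings, the $w_v$ are independent and uniform on cosets of $R$.

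If $R$ acts nontrivially on $M$, then $R\cap\calK\supset[R,\calK]$ has nonzero image in $M$. By (b), the average over the words vanishes.

Assume now that $R$ acts trivially. Then $\mathsf D(rw)=\mathsf D(r)+\mathsf D(w)$ for $r\in R$, and $\mathsf D(R)$ is a submodule. By (b) again, the average vanishes unless $\mathsf D(R)=0$, that is, unless $\mathsf D$ descends to $\calG_{\Sigma'}$.

Let $\Gamma$ be the quotient of $Q$ by the image of $R$. It is a quotient of $\calG_{\Sigma}$, and $M$ is a Galois module through $\Gamma$. The group $M\rtimes\Gamma$ is nilpotent, so a cocycle $\Gal_{\Q}\to M$ is determined by its values on the $\tau_q$. Hence the average of $\prod\lambda_v(\mathsf Dw_v)$ over the words is
\begin{equation}\label{eq:cocycles}
\sum_{\xi}\ \prod_{v\in V'}\one_{\xi(\tau_v)=0}\cdot\lambda_v(\xi(\sigma_v)).
\end{equation}
Here $\xi$ runs over the cocycles $\Gal_{\Q}\to M$ unramified outside $V'\cup\{p,p'\}$ with $\xi(\tau_p)=b$ and $\xi(\tau_{p'})=-b$.

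Let $\mathcal N:=\ker(\Gal_E\to\calG_{\Sigma})$, and condition on the cosets $\mathcal Ng_v$ for $v\in V'$. This fixes the map $\calF_{\Sigma}\to\calG_{\Sigma}$. It therefore fixes $\Gamma$, and whether $R$ acts trivially. The markings at $V'$ are still conjugated by independent Haar random elements of $\mathcal N$.

Conjugation by $g\in\mathcal N$ changes $\xi(\tau_v)$ and $\xi(\sigma_v)$ by the coboundary of $-\xi(g)$. The restriction of $\xi$ to $\mathcal N$ is a homomorphism whose image is a submodule containing $b$. So $\xi(g)$ is uniform in $M$. After averaging, the $v$-th factor of \eqref{eq:cocycles} becomes $f_v(\xi_v)$ for a function $f_v$ on $H^1(\Q_v,M)$. This function has modulus at most $1$ and does not depend on $p$ or $p'$.

For $m\in M^{\Gamma}$, let $\chi_m$ be the unramified homomorphism with $\sigma_v\mapsto m$. Then
\begin{equation}\label{eq:shift}
f_v(\xi_v+\chi_m)=\lambda_v(m)f_v(\xi_v).
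\end{equation}

\subsubsection{Step 4, duality}
A local class at $p$ with $\xi(\tau_p)=b$ exists if and only if $\sigma_pb=pb$, and likewise at $p'$. Assume both conditions. By Poitou--Tate duality \cite[VIII.6]{NSW} and \eqref{eq:tame}, a family $(\xi_v)_{v\in V'}$ of local classes comes from a cocycle $\xi$ as above if and only if
\[
h(\sigma_p)(b)\,h(\sigma_{p'})(b)^{-1}\prod_{v\in V'}\la\xi_v,h\ra_v=1\qquad\text{for all }h\in H^1_{V'}(M^*).
\]
When it does, the number of such $\xi$ is the number of cocycles unramified outside $V'$ whose classes vanish at $V'$. This number $C$ does not depend on $p$ or $p'$, and $C\le|M|^{|V'|}$. So the averaged sum \eqref{eq:cocycles} equals
\[
C\cdot\one_{\sigma_pb=pb}\,\one_{\sigma_{p'}b=p'b}\cdot\mathop{\EE}_{h\in H^1_{V'}(M^*)}\ \frac{h(\sigma_p)(b)}{h(\sigma_{p'})(b)}\prod_{v\in V'}\widehat f_v(h),
\qquad\widehat f_v(h):=\sum_{\xi_v}f_v(\xi_v)\la\xi_v,h\ra_v .
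\]
Note that $C\prod|\widehat f_v(h)|\le\exp(O(L^2))$.

Let $E'$ be the compositum of $E$ and the field with group $\Gamma$. The condition $\sigma_pb=pb$ depends only on $\sigma_p|_{E'}$. So does the average of $\Xi(w_p)$ over the word $w_p$.

\subsubsection{Step 5, completing the proof}
We show that the term of each $h$ has negligible mean over $p$.

Suppose first that $h$ is nonzero on $\Gal_{E'}$. Its image is then a nonzero submodule of $M^*$, which by (a) does not kill $b$. So $\gamma\mapsto h(\gamma)(b)$ is a nontrivial character of $\Gal_{E'}$. The extension of $E'$ cut out by $h$ is Galois over $\Q$ of bounded degree. It has odd degree over $E$ and is unramified outside $V'$. By Lemma \ref{lem:cheb}, the mean over $p$ is negligible.

Suppose next that $h$ vanishes on $\Gal_{E'}$. The group $\Gamma$ is generated by inertia at primes unramified in $E$, so $\Gal(E'/\Q)=\Gamma\times\Gal(E/\Q)$. Complex conjugation $\iota$ lies in the second factor and acts on $M^*$ by $-1$. As $e$ is odd, we may represent $h$ by a cocycle with $h(\iota)=0$.

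For $\gamma\in\Gamma$, the relation $\gamma\iota=\iota\gamma$ gives $h(\gamma)=-h(\gamma)$, so $h(\gamma)=0$. Since $\Gamma$ commutes with the second factor, all values of $h$ are $\Gamma$-invariant. Also $h$ is unramified at $\Sigma$. We now find $v\in V'$ and $m\in M^{\Gamma}$ with
\[
\lambda_v(m)\ne1\qquad\text{and}\qquad\la\chi_m,h\ra_v=1.
\]
\begin{itemize}
\item Suppose that $\Gamma$ acts nontrivially on $M$. By nilpotence, the submodule generated by the $(\gamma-1)M$ contains a nonzero invariant element $m$. The values of $h$ kill $m$, and (b) provides $v$.
\item Suppose that $\Gamma$ acts trivially. Then (c) provides $v\in\Sigma$ and $m$ with $\lambda_v(m)\neq1$. Both $\chi_m$ and $h$ are unramified at $v$, so they pair trivially.
\end{itemize}
By \eqref{eq:shift}, $\widehat f_v(h)=\lambda_v(m)\widehat f_v(h)$. Hence $\widehat f_v(h)=0$, and the term of $h$ vanishes. \qed

\section{Proof of the Mean Value Theorem}\label{sec:mean}

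We prove Theorem \ref{thm:mean}. By linearity and approximation, and after enlarging $S$, we may assume that $f$ is as in Proposition \ref{prop:volume}. It then suffices to show that $\mathcal M(B)\sim\mathcal V(B)$.

\subsection{Step 1, a common form for the two sides}
For $z_S\in\prod_{p\in S}R_p$, let $J(z_S,t)$ be the integral of $f$ over the part of $\wtU(\R)\times\prod_{p\in S}U_{z_p}(\Q_p)$ where $\prod_{v\in S\cup\{\infty\}}\Ht_v\le t$. It is nondecreasing in $t$ and vanishes for small $t$. It is $O(t^{1-\delta})$, because $\Ht_v^{\delta}$ is $\nu_v$-integrable.

For an integer $m\ge1$ prime to $S$, let $I(m)$ consist of $S$, the primes up to $L$, and the prime divisors of $m$. Sort the adelic points according to the value $m$ of $\prod_{p\notin S}\Ht_p$. By Lemma \ref{lem:local}, the primes outside $I(m)$ contribute a factor $1+O(1/L)$. Up to this factor, both $\mathcal M(B)$ and $\mathcal V(B)$ have the form
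\begin{equation}\label{eq:common}
\frac1{|F|}\sum_m\ \sum_{z\in\prod_{p\in I(m)}R_p}\mathsf n(m,z)\,J(z_S,B/m)\prod_{p\in I(m)\setminus S}a_p(z_p,v_p(m)).
\end{equation}
For $\mathcal M(B)$, the coefficient $\mathsf n=\mathsf n_1$ is $1$ if $z$ comes from some $\varphi\in\Hom^*$ unramified outside $I(m)$, and $0$ otherwise. For $\mathcal V(B)$ it is
\[
\mathsf n_0(m,z):=|F|^{-|I(m)|}\sum_{h\in\scrB}\prod_{p\in I(m)}\la z_p,h\ra_p\ \ge0.
\]
This holds for every choice of markings, so we may average over them. For $p\le B_1$, the functions $a_p$ and $\la\cdot,h\ra_p$ do not change with the random marking, and neither does $J$.

\subsection{Step 2, crude bounds}
We have $J(z_S,t)\ll t^{1+1/\log B}$. Insert this bound and use Lemma \ref{lem:local} in the resulting Euler product. It shows that \eqref{eq:common} is $\ll B(\log B)^{O(1)}$, even when $\mathsf n$ is replaced by $2^{\#\{p\mid m\}}$. So each of the following changes costs $o(B)$:
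\begin{itemize}
\item discard the $m$ with more than $L^2$ prime divisors;
\item discard the $m$ divisible by a prime $p>B_1$ in $\scrE$;
\item for $p>B_1$, replace $a_p(z,k)$ by $p^{k-1}\mathsf d(\sigma_p,z,k)$.
\end{itemize}
Indeed, they save the factors $2^{-L^2}$, $B_1^{-1/2}$ and $B_1^{-\delta}$ respectively. We make these changes and keep the notation $a_p$.

\subsection{Step 3, rich boxes}
Label each prime $p>B_1$ dividing $m$ by its cell, by $z_p$ and by $v_p(m)$. Put two terms $(m,z)$ in the same \emph{class} if they agree at the primes up to $B_1$ and have the same multiset of labels. A class amounts to a box, a vector $y$ and a choice of exponents. A uniformly random term of the class is a random sample of the box. The number $\mathsf n_0$ is constant on a class.

If the box is rich, Lemma \ref{lem:koch} shows that $\mathsf n_1$ is the indicator of $Y=y$. By Proposition \ref{prop:equi}, its average over the class and the markings is $\mathsf n_0$, up to a negligible error. By Step 2, these errors contribute $o(B)$ in total.

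The exponents $v_p(m)$ for $p>B_1$ are at most $\max\kappa_{\alpha}$. Hence, within a class, $m$ and $\prod a_p$ vary by a factor $(1+L^{-3})^{O(L^2)}=1+O(1/L)$. As $J$ is monotone, the contribution of the rich boxes to $\mathcal M(B)$ lies between their contributions to $\mathcal V(B^-)$ and $\mathcal V(B^+)$, where $B^{\pm}=B(1\pm O(1/L))$. This holds up to a factor $1+O(1/L)$ and an error $o(B)$, with the cells kept fixed. By Proposition \ref{prop:volume}, $\mathcal V(B^{\pm})\sim\mathcal V(B)$.

\subsection{Step 4, the other boxes}
It remains to show that the other boxes contribute $o(B(\log B)^{\rho-1})$, for $\mathsf n_1$ and for $\mathsf n_0$. First sum over the $z_p=(1,y_p)$ with $p\le L$, $p\notin S$ and $p\nmid m$. This removes these primes from the box. After that, the averages of $\mathsf n_1$ and of $\mathsf n_0$ are both $O(|F|^{-n'})$, where $n'$ is the number of high indices. For $\mathsf n_0$ this is clear. For $\mathsf n_1$ it is Proposition \ref{prop:upper}, since $\mathsf n_1$ vanishes unless the hypothesis of that proposition holds.

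By \eqref{eq:generate}, in a box that is not rich some $c_{\Delta}$ occurs at no more than $c$ high indices. Fix this $\Delta$. Define a multiplicative function $\mathsf b$, supported on the integers prime to $S$, by
\[
\mathsf b(p^k):=\sum_{z=(x,y)}a_p(z,k)\cdot
\begin{cases}
1&\text{if $p$ is not in a high cell},\\
|F|^{-1}&\text{if $p$ is in a high cell and }x\ne c_{\Delta},\\
(2|F|)^{-1}&\text{if $p$ is in a high cell and }x=c_{\Delta},
\end{cases}
\]
with $\mathsf b(p^k):=0$ for the primes discarded in Step 2. The contribution in question is $\ll\sum_{z_S}\sum_m\mathsf b(m)J(z_S,2B/m)$.

We have $\mathsf d(1,(c_{\Delta},1),\kappa_{\Delta})\ge1$. So Lemma \ref{lem:local}, the remark following it and the Chebotarev theorem give some $\eta>0$ with
\[
\sum_{m\ll B}\frac{\mathsf b(m)}m\ll(\log B_2)^{O(1)}(\log B)^{\rho-\eta}.
\]
Lemma \ref{lem:local} also gives $\sum_{p^k\le t}\mathsf b(p^k)\log p^k\ll t$. Using $\log t\le t/m+\sum_{p^k\|m}\log p^k$ we deduce, for $1\le t\ll B$,
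\[
\sum_{m\le t}\mathsf b(m)\ll\frac{t}{\log2t}\sum_{m\le t}\frac{\mathsf b(m)}m\ll\frac t{\log2t}\,L^{O(1)}(\log B)^{\rho-\eta}.
\]
Finally, sum over dyadic ranges of $B/m$ and use $J(z_S,t)\ll t^{1-\delta}$. The contribution is $\ll L^{O(1)}B(\log B)^{\rho-1-\eta}$. This proves Theorem \ref{thm:mean}. \qed

\section{Equidistribution, Focusing and Counting}\label{sec:count}

Theorem \ref{thm:mean} says that $\pi_*\mu_B/(B(\log B)^{\rho-1})$ converges to $c_0\nu$ on $X(\A)$. Since $\nu$ is a product measure, open and closed conditions at finitely many primes become independent for $\mu_B$ in the limit. We use this to show that $\rmm_{\wtu}$ is close to the Haar measure on average.

\subsection{Counting follows from equidistribution}
A \emph{test function} is a compactly supported function on $[G]$ that is smooth under $G(\R)$ and invariant under an open subgroup of $G(\A_f)$. Consider the following condition.
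\begin{itemize}
\item[(E)] For every test function $\psi$, and every continuous $f>0$ depending on finitely many places,
\[
\int f(\wtu)\Bigl(\rmm_{\wtu}(\psi)-\int\psi\,dg\Bigr)d\mu_B(\wtu)=o\bigl(B(\log B)^{\rho-1}\bigr).
\]
\end{itemize}

\begin{lem}\label{lem:smooth}
The upper bound in Theorem \ref{thm:order} holds. If \textup{(E)} holds, then the limit in Theorem \ref{thm:main} exists and equals $c_0\int f\,d\nu$.
\end{lem}

\begin{proof}
We may assume that $f$ is as in (E). The section $\omega^{\vee}$ is $G$-invariant and $X$ is projective. So for $g$ in a small neighborhood $\mathcal O$ of the identity in $G(\A)$, the ratios $\Ht(gu)/\Ht(u)$ and $f(gu)/f(u)$ lie in $[(1+\ep)^{-1},1+\ep]$ for all $u$.

Let $\psi\ge0$ be a test function of integral $1$ supported in the image of $\mathcal O$. Up to factors $1+\ep$, the sum of $f(u)$ over $\Ht(u)\le B$ lies between the values of \eqref{eq:unfold} at $(1+\ep)^{-1}B$ and at $(1+\ep)B$. Both claims now follow from Theorem \ref{thm:mean}. For the first, use that $\psi$ is bounded. For the second, use (E) and let $\ep\to0$.
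\end{proof}

\subsection{Large stabilizers}
We need the following special case of the equidistribution theorem of Gorodnik and Oh \cite[\S1.3]{GO}, which relies on Ratner's measure classification.

\begin{thm}\label{thm:GO}
Let $H_j\subset G$ be simply connected semisimple $\Q$-subgroups with finite centralizers, all quasi-split at one common prime. Let $g_j\in G(\A)$. After passing to a subsequence, the invariant probability measures on $g_jH_j(\A)G(\Q)/G(\Q)$ converge to a probability measure. Moreover, there are a connected $\Q$-subgroup $M$ and elements $\delta_j\in G(\Q)$, $h_j\in H_j(\A)$ such that $\delta_j^{-1}H_j\delta_j\subset M$ and $g_jh_j\delta_j$ converges. If $M=G$, the limit is the Haar measure.
\end{thm}

\begin{prop}\label{prop:C1}
Condition \textup{(C1)} implies \textup{(E)}.
\end{prop}

\begin{proof}
Let $\mathscr L$ be the finite set of connected groups $H^{\circ}\subset M\subsetneq G$ over $\Qbar$ that are normalized by $H$. For $M\in\mathscr L$, the variety $G/MH$ is affine of positive dimension. So there is a nonconstant equivariant morphism $\iota_M$, defined over $E$, from $U$ to a representation of $G$, which factors through $G/MH$.

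The map $\iota_M$ has a pole along some geometric component of $D$. On a $G$-stable dense open subset $D_M$ of that component, it extends to the projective closure of the representation, with values at infinity.

For each large prime $p$ that splits completely in $E$, fix an embedding $E\subset\Q_p$. Call a point of $X(\Q_p)$ \emph{$M$-polar} if it reduces into $D_M$. Such points form an open and closed $G(\Z_p)$-stable set of $\nu_p$-measure $\gg1/p$. If $u\in U(\Q_p)$ is $M$-polar, then $\iota_M(u)$ is not integral.

Fix $\ep>0$ and $\psi$. Given large numbers $t_0<t_1<\cdots$, let $\scrC_j\subset X(\A)$ be the open and closed set of points $u$ such that
\begin{itemize}
\item $u_p\in U(\Z_p)$ for some $p\in(t_0,t_1]$;
\item for every $1\le i\le j$ and $M\in\mathscr L$, some $u_p$ with $p\in(t_i,t_{i+1}]$ is $M$-polar.
\end{itemize}
The sum of $1/p$ over the split primes diverges. So we can choose the $t_i$ such that the complement of every $\scrC_j$ has $\nu$-measure less than $\ep$. By Theorem \ref{thm:mean}, it suffices to find one $j$ such that
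\[
\Bigl|\rmm_{\wtu}(\psi)-\int\psi\,dg\Bigr|<\ep\qquad\text{for all $\varphi\in\Hom^*$ and all $\wtu\in U_{\varphi}(\A)$ lying over $\scrC_j$.}
\]

Suppose that for every $j$ there is a counterexample $g_j\wtu_j$, with $g_j\in G(\A)$ and $\wtu_j\in U_{\varphi_j}(\Q)$. Along a subsequence, these points are integral at one fixed good prime. The stabilizers $H_j$ of the $\wtu_j$ are quasi-split at this prime.

Apply Theorem \ref{thm:GO}, and replace $(g_j,\wtu_j)$ by $(g_jh_j\delta_j,\delta_j^{-1}\wtu_j)$. Then $g_j$ converges, and all the $H_j$ lie in one proper connected $\Q$-subgroup $M'$. Write $\wtu_j=a_jH^{\circ}$ with $a_j\in G(\Qbar)$. The groups $a_j^{-1}M'a_j$ contain $H^{\circ}$. After passing to a subsequence they all equal one group $M$.

For $\gamma\in\Gal_E$, the element $a_j^{-1}\gamma(a_j)$ lies in $H$ and lifts $\varphi_j(\gamma)$. It normalizes $M$, because $M$ and $M'$ are defined over $E$. Since $\varphi_j(\Gal_E)=F$, we get $M\in\mathscr L$.

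All the $a_j$ lie in one coset of the normalizer of $M$, and $M$ has finite index in its normalizer. So $\iota_M(\pi\wtu_j)$ takes finitely many values. Hence there is $t$ such that, for all $p>t$ and all $j$, this vector is integral at $p$ and $g_{j,p}\in G(\Z_p)$. But for large $j$, the point $g_j\pi\wtu_j$ is $M$-polar at some $p>t$. Then so is $\pi\wtu_j$, a contradiction.
\end{proof}

\subsection{Finite stabilizers}
Assume (C2). Now $U_{\varphi}$ is a trivial $G$-torsor, and $\rmm_{\wtu}$ is the Dirac mass at a point $[\wtu]\in[G]$. We have $[g\wtu]=g[\wtu]$.

\subsubsection{A Hecke operator from the boundary}
Let $W'$ be the normalization of $W$ in $G$, and choose a geometric component of its boundary. By the local structure of group embeddings \cite[Ch.~6]{BK}, there is a nontrivial cocharacter $\lambda$ over $E$ with the following properties. The map $(g_1,g_2,t)\mapsto g_1\lambda(t)g_2$ sends $t=0$ dominantly and transversally to this component. The invariant form has a pole of order $\kappa$ along it, where $\kappa-1$ is the sum of the positive values of the roots on $\lambda$.

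An element of $G$ whose right action fixes this component pointwise is central. So $W'\to W'/H$ is \'etale at its generic point. By (C2), $X\to W'/H$ is a birational morphism. Thus $(g_1,g_2,t)\mapsto g_1\lambda(t)g_2H$ has the same properties with respect to a geometric component of $D$.

Let $p$ be a large prime that splits completely in $E$. Put $K_p:=G(\Z_p)$ and $\Omega_p:=K_p\lambda(p)K_p$. This double coset is a union of $\asymp p^{\kappa-1}$ cosets of $K_p$.

Let $u\in U(\Z_p)$, and write $u=g_0H$ with $g_0\in G(\Z_p^{\mathrm{ur}})$. For $k_1,k_2\in K_p$, the point $k_1\lambda(p)k_2u$ has height $p^{\kappa}$, unless $(k_1,k_2g_0)$ reduces into a fixed proper subvariety of $G\times G$. Hence
\begin{equation}\label{eq:generic}
\Ht_p(gu)=p^{\kappa}\quad\text{for all $g\in\Omega_p$ outside a subset of relative measure }O(1/p).
\end{equation}
Let $\mathscr T_p:=\{u\in\Omega_pU(\Z_p)\mid\Ht_p(u)=p^{\kappa}\}$. It is open and closed in $X(\Q_p)$, and $\nu_p(\mathscr T_p)\asymp1/p$.

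The preimage of $\mathscr T_p$ in $U_{\varphi}(\Q_p)$ is empty if $\varphi$ ramifies at $p$. Otherwise $U_{\varphi}(\Z_p)$ is a single $K_p$-orbit, and by \eqref{eq:generic} the preimage fills all but a proportion $O(1/p)$ of $\Omega_pU_{\varphi}(\Z_p)$.

For $y\in[G]$, let $\mathsf T_p\psi(y)$ be the average of $\psi(gy)$ over $g\in\Omega_p$. Since $G$ is simply connected and $\Q$-almost simple, there is $\theta>0$ such that
\begin{equation}\label{eq:gap}
\Bigl\lVert\mathsf T_p\psi-\int\psi\,dg\Bigr\rVert_{L^2}\ll_{\psi}p^{-\theta}
\end{equation}
for every test function $\psi$. This is the spectral gap for Hecke operators; see \cite{COU,Clo} and \cite[\S3]{GMO}.

\begin{lem}\label{lem:hecke}
Given a test function $\psi$ and $\ep>0$, there is $C$ such that $|\mathsf T_p\psi([\wtu])-\int\psi\,dg|<\ep$ whenever $p>C\Ht(\wtu)^C$. If $G$ is anisotropic, it suffices that $p>C$.
\end{lem}

\begin{proof}
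For large $p$, the functions $\mathsf T_p\psi$ are invariant under a fixed compact open subgroup of $G(\A_f)$, and they are uniformly Lipschitz under $G(\R)$. So if the inequality fails at $y=[\wtu]$, it fails with $\ep/2$ on $\mathcal Oy$, for a fixed neighborhood $\mathcal O$ of the identity. By \eqref{eq:gap}, $\mathcal Oy$ has measure $O(p^{-2\theta})$. If $G$ is anisotropic, then $[G]$ is compact and this bounds $p$.

In general we show that $\mathcal Oy$ has measure $\gg\Ht(\wtu)^{-O(1)}$. Embed $G$ in some $\SL_N$. Write $\wtu=ga$ with $g\in G(\A)$ and $a\in U_{\varphi}(\Q)\subset G(\Qbar)$. The matrix entries are integral over $\Q[U]$, and all $\kappa_{\alpha}$ are positive. So at every place above $v$,
\[
\lVert(g_va)^{\pm1}\rVert\le C_v\Ht_v(\wtu)^{O(1)},
\]
with constants $C_v$ independent of $\varphi$ and $\wtu$, and equal to $1$ for almost all $v$.

Let $1\ne\gamma\in G(\Q)$. Suppose that $g\gamma g^{-1}$ has its finite part in a fixed compact group and its real part within $r$ of the identity. The product formula for the nonzero matrix
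\[
a^{-1}(\gamma-1)a=(ga)^{-1}(g\gamma g^{-1}-1)(ga)
\]
gives $r\gg\Ht(\wtu)^{-O(1)}$. So a neighborhood of the identity of measure $\gg\Ht(\wtu)^{-O(1)}$ maps injectively into $\mathcal Oy$.
\end{proof}

\subsubsection{The anisotropic case}

\begin{prop}\label{prop:C2}
If \textup{(C2)} holds and $G$ is anisotropic, then \textup{(E)} holds.
\end{prop}

\begin{proof}
Fix $\ep>0$. Choose $t_0>1/\ep$ larger than the constant of Lemma \ref{lem:hecke} and than the primes on which $f$ depends. Choose $t_1$ such that, outside a set of $\nu$-measure $\ep$, we have $u_p\in\mathscr T_p$ for some split $p\in(t_0,t_1]$. By Theorem \ref{thm:mean}, the exceptional set contributes $O(\ep B(\log B)^{\rho-1})$ to (E).

Partition the rest according to the least such $p$. Fix $\varphi$ and all coordinates of $\wtu$ other than $\wtu_p$. As $\wtu_p$ ranges over the preimage of $\mathscr T_p$, both $\Ht$ and $f$ are constant. The average of $\psi([\wtu])$ is a value of $\mathsf T_p\psi$, up to $O(1/p)$. By Lemma \ref{lem:hecke}, it equals $\int\psi\,dg+O(\ep)$.
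\end{proof}

\subsection{Wrap-up}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Condition (E) holds by Proposition \ref{prop:C1} or Proposition \ref{prop:C2}. By Lemma \ref{lem:smooth}, the limit is $c_0\int f\,d\nu$. We have $c_0=\alpha(X)$ by Lemma \ref{lem:pic}, and $\beta(X)=1$ by Lemma \ref{lem:brauer}. Since $\nu$ has full support, $X(\Q)$ is dense in $X(\A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:order}]
The upper bound is in Lemma \ref{lem:smooth}. Assume (C2), and fix a test function $\psi\ge0$ of integral $1$. A compact subset of $G(\A)$ distorts heights by a bounded factor. By \eqref{eq:unfold}, it therefore suffices to prove
\[
\int\psi([\wtu])\,d\mu_B\gg B(\log B)^{\rho-1}.
\]

Let $\eta>0$ be small. Take a point $\wtu$ with $\Ht(\wtu)\le B^{\eta}$, and a split prime $p$ with
\[
B^{1/(2\kappa)}<p\le(B/\Ht(\wtu))^{1/\kappa}.
\]
Then $\wtu_p$ is integral. Replace it by any point over $\mathscr T_p$. The new points have height at most $B$, and the measure is multiplied by $\asymp p^{\kappa-1}$. By Lemma \ref{lem:hecke}, the average of $\psi$ over them is at least $1/2$ if $\eta$ is small enough.

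Different primes $p$ give disjoint sets, since $p$ is the only prime above $B^{1/(2\kappa)}$ at which the new point is not integral. The sum of $p^{\kappa-1}$ over the allowed primes is $\gg B/(\Ht(\wtu)\log B)$. Hence
\[
\int\psi([\wtu])\,d\mu_B\gg\frac B{\log B}\int\frac{d\mu_{B^{\eta}}(\wtu)}{\Ht(\wtu)}\gg B(\log B)^{\rho-1},
\]
by Theorem \ref{thm:mean} and partial summation.
\end{proof}

\end{document}
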